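# A Weyl law and a classification of solutions for the prescribed fractional $Q$-curvature problem on $\mathbb S^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the whole set of conformal metrics on $\mathbb S^n$ with prescribed $Q$-curvature $K$ of order $2\sigma$ when $n-2\sigma>4$. This includes the Nirenberg problem in all dimensions $n\ge7$. No symmetry or energy bound is assumed. For non-degenerate $K$, the solution set is compactified by singular solutions that are infinite towers of bubbles. For an open dense set of $K$, the solutions form finitely many lattices, and the number of those with volume at most $V$ obeys a Weyl law whose exponent and constant are given by the singular solutions. For $K=1+\varepsilon f$ with $f$ generic, we find all solutions, count exactly those with any given number of bubbles, and obtain a necessary and sufficient condition for solvability.

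## 1. Introduction

The Nirenberg problem asks for the functions on the round sphere $(\mathbb S^n,g_0)$ that are scalar curvatures of conformal metrics. It has an analogue of every order $2\sigma\in(0,n)$. Put
$$a=\frac{n-2\sigma}{2},\qquad p=\frac{n+2\sigma}{n-2\sigma},\qquad \omega=|\mathbb S^n|.$$
Normalize the $Q$-curvature of order $2\sigma$ to be $1$ for $g_0$. It equals $K$ for the metric $v^{2/a}g_0$ exactly when
$$P_\sigma v=c(n,\sigma)Kv^p,\qquad v>0\quad\text{on }\mathbb S^n, \tag{1.1}$$
where $P_\sigma$ is the conformally covariant operator of order $2\sigma$ and $c(n,\sigma)=P_\sigma1$. Equivalently,
$$v=G(Kv^p),\qquad G\varphi(\zeta)=c_0\int_{\mathbb S^n}\frac{\varphi(\zeta')}{|\zeta-\zeta'|^{2a}}\,d\zeta', \tag{1.2}$$
with $c_0$ fixed by $G1=1$. The volume of the metric is $\operatorname{Vol}(v)=\int v^{p+1}$, and is comparable to the energy.

For Morse functions $K$, there is a compactness and degree theory when $n-2\sigma\le2$. For scalar curvature it is due to Bahri and Coron [4], Chang, Gursky and Yang [6], Schoen and Zhang [21], and Li [13]; see [15] for a recent refinement. Jin, Li and Xiong [12] treated general $\sigma$ when the flatness order of $K$ exceeds $n-2\sigma$. Li, Tang and Zhou [17] obtained optimal compactness, a degree-counting formula and the location of blow up for $n-2\sigma=2$, $\sigma>1$. Flatness order $n-2\sigma$ is covered for all $\sigma$ in [16].

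Much less is known in high dimensions, even for $\sigma=1$. Chen and Lin [8] proved local estimates by moving planes, and in [9] they found examples of blow up with unbounded energy for $n\ge7$. Wei and Yan [23] constructed infinitely many solutions for certain symmetric $K$. For Morse functions, subcritical blow up with bounded energy was classified by Malchiodi and Mayer [18] and by Ahmedou, Ben Ayed and El Mehdi [1]. This gives existence under pinching conditions [18], and at least $N$ solutions for certain $K$ whose oscillation is below a threshold depending on $N$ [2]. None of these works describes all the solutions, or bounds their number from above.

The aim of this paper is to find what replaces the compactness theorem and the counting formula of [13, 17] when the energy is unbounded. **We assume throughout that $n-2\sigma>4$, that is, $a>2$.**

Let $\mathscr N$ be the set of $f\in C^2(\mathbb S^n)$ whose critical points are non-degenerate and satisfy $\Delta_{g_0}f\ne0$. Let $\mathscr A=\{K\in\mathscr N:K>0\}$. We write $\mathscr K$ for the critical set and $\mathscr K^-$ for its part where the Laplacian is negative. For $q\in\mathscr K$ put
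$$\Lambda_q=-\kappa\frac{\Delta_{g_0}K(q)}{K(q)},\qquad \kappa=\frac{4^{1-a}c_0\,\omega}{n(n-2)},\qquad \omega_q=\omega K(q)^{-n/2\sigma}. \tag{1.3}$$
In stereographic coordinates $x$ centered at $q$, the bubble of scale $\mu$ is
$$V_{q,\mu}=K(q)^{-\frac1{p-1}}\Big(\frac{\mu(1+|x|^2)}{\mu^2+|x|^2}\Big)^a .$$
Its volume is $\omega_q$. Let $\mathscr M_K$ be the set of positive continuous solutions of (1.2).

**Definition 1.1.** $\overline{\mathscr M}_K$ is the set of solutions $v\in L^p(\mathbb S^n)$ of (1.2) that are positive and continuous off $\mathscr K$ and satisfy
$$\liminf_{\zeta\to q}|\zeta-q|^av(\zeta)=0\qquad\text{for all }q\in\mathscr K .$$
It carries the $L^1$ topology. $\operatorname{Sing}(v)$ is the set of points near which $v$ is unbounded.

We begin with compactness.

**Theorem 1.1.** *Let $K\in\mathscr A$, $K_i\to K$ in $C^2$, and $v_i\in\overline{\mathscr M}_{K_i}$. Along a subsequence the following hold.*

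1. *$v_i\to v\in\overline{\mathscr M}_K$ in $L^p$ and locally uniformly off $\operatorname{Sing}(v)$. The set of blow up points of $\{v_i\}$ is $\operatorname{Sing}(v)$, and it lies in $\mathscr K^-$.*
2. *For each $q\in\operatorname{Sing}(v)$ there are $\mu_j\downarrow0$ such that $\mu_{j+1}^{a-2}=(1+o(1))\Lambda_q\mu_j^a$, and $v=(1+o(1))\sum_jV_{q,\mu_j}$ as $\zeta\to q$.*
3. *If $v_i\in\mathscr M_{K_i}$ and $B$ is a small ball around $q\in\operatorname{Sing}(v)$, then*
$$\int_Bv_i^{p+1}=\frac{\omega_q+o(1)}{\log\frac{a}{a-2}}\,\log\log\max_Bv_i .$$

The main result determines the structure of the solution set. Write $\mathbb N=\{1,2,\dots\}$ and $\overline{\mathbb N}=\mathbb N\cup\{\infty\}$.

**Theorem 1.2.** *There is an open dense subset $\mathscr G$ of the positive functions in $C^2(\mathbb S^n)$, with $\mathscr G\subset\mathscr A$, such that the following holds for $K\in\mathscr G$.*

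*The space $\overline{\mathscr M}_K$ is homeomorphic to a finite disjoint union of spaces $\overline{\mathbb N}^{\,T}$ with $T\subset\mathscr K^-$ (a point if $T=\emptyset$). The element with index $(k_q)_{q\in T}$ is singular exactly at those $q$ for which $k_q=\infty$. If $\overline{\mathscr M}_K\neq\emptyset$ and $d=\max_{v\in\overline{\mathscr M}_K}\#\operatorname{Sing}(v)$, then*
$$\lim_{V\to\infty}\frac{\#\{v\in\mathscr M_K:\operatorname{Vol}(v)\le V\}}{V^d}=\frac1{d!}\sum_{\substack{v\in\overline{\mathscr M}_K\\ \#\operatorname{Sing}(v)=d}}\ \prod_{q\in\operatorname{Sing}(v)}\frac1{\omega_q}\ \in(0,\infty). \tag{1.4}$$*

The next result shows that the compactification is optimal for every $K\in\mathscr A$.

**Theorem 1.3.** *Let $K\in\mathscr A$. Every $v\in\overline{\mathscr M}_K$ is a limit of solutions $v_i\in\mathscr M_{K_i}$ with $K_i\to K$ in $C^2$. Hence the possible blow up sets of such sequences are exactly the sets $\operatorname{Sing}(v)$, $v\in\overline{\mathscr M}_K$.*

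Near constant curvature we can list all solutions. For $f\in\mathscr N$ and $z$ in the unit ball of $\mathbb R^{n+1}$ let
$$V_z(\zeta)=\Big(\frac{1-|z|^2}{|\zeta-z|^2}\Big)^a,\qquad\Gamma_f(z)=\int_{\mathbb S^n}fV_z^{p+1}.$$
For $T\subset\mathscr K^-$ with $\#T\ge2$, consider the system
$$t_q^{a-2}\sum_{q'\in T\setminus\{q\}}g_{qq'}t_{q'}^a=-\kappa\Delta_{g_0}f(q),\quad t_q>0\quad(q\in T),\qquad g_{qq'}=\Big(\frac2{|q-q'|}\Big)^{2a}. \tag{1.5}$$
Let $\mathscr N^*$ be the set of $f\in\mathscr N$ for which all critical points of $\Gamma_f$ and all solutions of the systems (1.5) are non-degenerate. It is open and dense in $C^2$. For $f\in\mathscr N^*$, the number $N_0$ of critical points of $\Gamma_f$ and the numbers $N_T$ of solutions of (1.5) are finite, and $N_T\ge1$ (Lemma B.2).

For $K=1+\varepsilon\tilde f$ with $\tilde f$ close to $f$, we identify the critical points of $K$ with those of $f$. A *core* is one of the following.

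- **(a)** A critical point $z$ of $\Gamma_f$ together with a possibly empty set $T\subset\mathscr K^-$. We put $v_0=V_z$ and $\bar\mu_q=(\Lambda_q/V_z(q))^{1/(a-2)}$.
- **(b)** A set $T$ together with a solution $t$ of (1.5). We put $v_0=0$ and $\bar\mu_q=t_q\,\varepsilon^{1/(2a-2)}$.

**Theorem 1.4.** *Let $f\in\mathscr N^*$ and $m=\#\mathscr K^-$. Let $K=1+\varepsilon\tilde f$, with $\varepsilon>0$ and $\|\tilde f-f\|_{C^2}$ sufficiently small. For each core and each $k\in\mathbb N^T$ there is exactly one $v\in\mathscr M_K$ of the form*
$$v=(1+o(1))\Big(v_0+\sum_{q\in T}\sum_{j\le k_q}V_{q,\mu_{q,j}}\Big), \tag{1.6}$$
$$\mu_{q,1}=(1+o(1))\bar\mu_q,\qquad \mu_{q,j+1}^{a-2}=(1+o(1))\Lambda_q\mu_{q,j}^a, \tag{1.7}$$
*and there are no other solutions. Here $o(1)\to0$ as $\varepsilon\to0$ and $\tilde f\to f$, uniformly on $\mathbb S^n$ and in $k$ and $j$. In particular, for every $l\ge1$ the number of solutions with $l$ bubbles, counting $V_z$ as one, is exactly*
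$$N_0\binom{l+m-2}{m-1}+\sum_{T\subset\mathscr K^-,\ \#T\ge2}N_T\binom{l-1}{\#T-1}.$$

**Corollary 1.1.** *In the setting of Theorem 1.4, equation (1.1) is solvable if and only if $m\ge2$ or $\Gamma_f$ has a critical point. In that case the number of solutions of volume at most $V$ is comparable to $V^m$ as $V\to\infty$. Thus arbitrarily large exponents $d$ occur in (1.4) on open sets of $K$.*

**Remark 1.1.** Several ingredients have predecessors.

- For $\sigma=1$, the one-bubble solutions in Theorem 1.4 go back to Chang and Yang [7] and Ambrosetti, Garcia Azorero and Peral [3]. Two-peak solutions were found by Cao, Noussair and Yan [5].
- The use of the Pohozaev identity to measure the neck between two bubbles, and the appearance of singular limits, come from [8, 9].
- Towers of a fixed height were built without symmetry, for other equations, by Premoselli [20].
- Uniqueness through differences of local Pohozaev identities is the method of Deng, Lin and Yan [11].
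- Moduli spaces of singular solutions of constant scalar curvature were studied in [19].

The main difficulty here is that existence, uniqueness and differentiable dependence are needed uniformly over all heights, including infinite ones, for a fixed $K$.

Section 2 analyzes blow up and proves Theorem 1.1. Its first step is a convexity argument in $L^1$, which needs neither an energy bound nor moving planes. Section 3 shows that there is exactly one tower of each height over given exterior data, and deduces Theorems 1.2–1.4. Appendix A contains facts about integral equations, and Appendix B contains elementary computations.

## 2. Blow up behavior and the compactness result

In this section and in Section 3.1 we consider sequences $K_i=1+\varepsilon_if_i$ with $f_i\to f\in\mathscr N$ in $C^2$. Either $\varepsilon_i=1$ and $1+f>0$, or $\varepsilon_i\downarrow0$. We drop the index $i$ and pass to subsequences freely. Constants are independent of $i$, and $\asymp$ means comparable up to such constants. A statement proved along an arbitrary sequence of choices is uniform in those choices.

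On $\mathbb R^n$ let
$$I(F)=c_0|x|^{-2a}*F,\qquad U_\mu=\Big(\frac{2\mu}{\mu^2+|x|^2}\Big)^a,\qquad U=U_1 .$$
Near $q\in\mathscr K$ we use stereographic coordinates centered at $q$, put $u=K(q)^{1/(p-1)}Uv$, and replace $K$ by $K/K(q)$. Then (1.2) becomes $u=I(F)$ with $F=Ku^p$ and $K(0)=1$. Moreover $|\nabla K|\le C\varepsilon|x|$, and
$$\nabla K(x)=\varepsilon\,(Hx+o(|x|))\ \text{ as }x\to0,\qquad \frac{4^a}{c_0}\Lambda_q=-\frac{\varepsilon\omega(\operatorname{tr}H+o(1))}{n(n-2)}, \tag{2.1}$$
where $H$ is a fixed invertible symmetric matrix with $\operatorname{tr}H\ne0$. Fix $\rho>0$ such that the coordinate balls $B_{20\rho}$ around the critical points are disjoint.

The *frame* of a bubble $\hat U=U_\mu(\cdot-\xi)$ is the sphere obtained by putting
$$y=\frac{x-\xi}{\mu},\qquad Y(y)=\frac{(2y,|y|^2-1)}{1+|y|^2}\in\mathbb S^n .$$
Its volume element is $U(y)^{p+1}dy$. By conformal invariance, $u=I(F)$ reads $u/\hat U=G(F/\hat U^p)$ in this frame.

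### 2.1. Description of the blow up behavior

Let $v=v_i\in\overline{\mathscr M}_{K_i}$.

**Lemma 2.1.** *For large $i$, $v\le C\operatorname{dist}(\cdot,\mathscr K)^{-a}$.*

*Proof.* Suppose not. The usual selection of almost maximal points gives centers $\xi$, which we take near the origin of a stereographic chart, and scales $\mu=o(\operatorname{dist}(\xi,\mathscr K))$, such that $\mu^au(\xi+\mu\,\cdot)$ converges locally uniformly to some $u_\infty>0$. Normalize $K(\xi)=1$. Then $u_\infty=I(u_\infty^p)+c$ with $c\ge0$, and $c=0$ because $I(1)=\infty$. By (A1), $u_\infty$ is a bubble, and we may assume that it is $U$.

In the frame of $\hat U=U_\mu(\cdot-\xi)$ write $u/\hat U=1+w$. Then $w\to0$ locally uniformly off the north pole $e_{n+1}$. The equation bounds $\int(1+w)^p$. So $w$ is bounded in $L^s$ for a fixed $s\in(1,n/2a)$, and $w\to0$ in $L^1$. As a function of the rescaled parameters $(\xi,\mu)$, the vector $\int Yw$ therefore converges in $C^1$ to the corresponding function for $U$, which has a non-degenerate zero. After changing $\xi/\mu$ and $\log\mu$ by $o(1)$, we may assume $\int Yw=0$.

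Put $N=(1+w)^p-1-pw$. By convexity, $N\ge0$. The equation is
$$w-pGw=G\big((K-1)(1+pw)+KN\big). \tag{2.2}$$
Let $\nu=\int KN$ and $\varrho=\mu|\nabla K(\xi)|$. Since $f$ is Morse, $\varepsilon\mu^2=o(\varrho)$. Hence $(K-1)/\varrho\to\langle e,y\rangle$ in $L^1$, for some unit vector $e$. Also $\|K-1\|_{s'}\to0$. By (A2),
$$\|w\|_s\le C(\varrho+\nu)+o(1)\|w\|_s,$$
so $\|w\|_s\le C(\varrho+\nu)$. Off any neighborhood of $e_{n+1}$ we have $N=o(1)|w|$. Thus $\int YKN=\nu e_{n+1}+o(\varrho+\nu)$.

Now test (2.2) against $Y$. The left side gives $0$, so by (B.1)
$$\frac{\omega\varrho}{n}(e,0)+\nu e_{n+1}=o(\varrho+\nu).$$
The two vectors on the left are orthogonal, which is a contradiction. ∎

Fix $q\in\mathscr K$ and define
$$M(r)=c_0\int_{B_r}F,\qquad b(r)=c_0\int_{|y|>r}\frac{F}{|y|^{2a}},\qquad S_-=Mr^{-a},\quad S_+=b\,r^a,\quad S=S_-+S_+ .$$
Primes denote derivatives in $t=\log r$. With $\Phi=c_0r^{1-a}\int_{\partial B_r}F$ we have
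$$S'=a(S_+-S_-),\qquad S''=a^2S-2a\Phi. \tag{2.3}$$
The cutoff $\chi_r$ is defined in Appendix A.

**Lemma 2.2.** *There is $\eta_0>0$ such that the following hold.*

*(i) $|x|^au(x)\asymp S(|x|)$ for $0<|x|\le8\rho$. The ratio tends to $1$ when $|x|+S(|x|)\to0$.*

*(ii) $S''>0$ wherever $S\le\eta_0$. If $S\le\eta\le\eta_0$ on $(r_1,r_2]$, where $0\le r_1<r_2\le8\rho$, then on this interval*
$$(M(r)-M(r_1))r^{-a}+(b(r)-b(r_2))r^a\le C\eta^{p-1}S(r)\le\tfrac14S(r). \tag{2.4}$$
*In particular, if $r_1=0$ then $u\le Cb(r_2)$ on $B_{r_2}$.*

*(iii) For $r\le\rho$, uniformly as $S(r)\to0$,*
$$\frac an\int\chi_ru^{p+1}x\cdot\nabla K=-\frac a{c_0}S_-S_++o(S^2),\qquad\Big|\int\chi_ru^{p+1}\nabla K\Big|\le\frac{CS^2}r . \tag{2.5}$$
*Consequently,*
$$S_-S_+\le\tfrac18S^2+C\varepsilon r^2\quad\text{wherever }S\le\eta_0. \tag{2.6}$$

*Proof.* (i) The lower bound follows from $|x-y|\le2\max(|x|,|y|)$. For the upper bound, rescale to $|x|=1$. On a fixed annulus around the unit sphere, $F\le Cu$ by Lemma 2.1, and $\|u\|_{L^1}\le CS(1)$. The rest of $F$ contributes at most $CS(1)$ to $u$ on a smaller annulus. Finitely many applications of Young's inequality on shrinking annuli give $u\le CS(1)$.

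By (2.3), $|S'|\le aS$. So the annulus $|x|/R<|y|<R|x|$ contributes $O_R(S^p)$ to both $|x|^au(x)$ and $S(|x|)$. Elsewhere the two kernels agree up to a factor $1+O(1/R)$. This proves the second assertion.

(ii) By (i), $\Phi\le CS^p$. Hence $S''\ge a^2S/4$ where $S\le\eta_0$. Comparison with exponentials gives $\int S^{p-1}dt\le C\eta^{p-1}$ over the interval. The left side of (2.4) is the integral of $e^{-a|t-t'|}\Phi(t')$ over the interval, and $e^{-a|t-t'|}S(t')\le S(t)$.

(iii) Apply (A.1) with the cutoff $\chi_r-\chi_s$. By (A.3), the terms at radius $s$ are $O(S(s)^2)$ for the dilation and $O(S(s)^2/s)$ for the translations. Since $\liminf_{s\to0}S=0$, the first formula of (2.5) follows from (A.4). Its left side is $O(\varepsilon r^2)$, which gives (2.6).

By (2.6), $S(s)\le Cs$ at critical points with $S\le\eta_0$. If such points do not accumulate at $0$, then $S\le\eta_0$ near $0$, and $S=O(s^a)$ by (ii). In both cases $\liminf_{s\to0}S^2/s=0$. The second formula of (2.5) follows. ∎

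**Lemma 2.3.** *If $r\to0$, then along a subsequence $r^au(r\,\cdot)$ converges, locally uniformly in $\mathbb R^n\setminus\{0\}$, to $0$ or to some $U_\lambda(\cdot-\xi)$.*

*Proof.* A limit satisfies $u_\infty=I(u_\infty^p)$ and $u_\infty\le C|x|^{-a}$, and the rescaled $S$ converges in $C^2_{loc}$ to its function $S_\infty$. Let $u_\infty\ne0$. By (2.6), $S_\infty$ has no critical point in $\{S_\infty\le\eta_0\}$.

Suppose $S_\infty<\eta_0$ somewhere. Then $S_\infty\le\eta_0$ near $0$ or near $\infty$, and after a Kelvin transform we may assume the former. By Lemma 2.2(ii), $u_\infty$ is bounded near $0$. So it is a bubble by (A1).

It remains to exclude $S_\infty\ge\eta_0$. In that case let $r'$ be the largest radius below $r$ with $S(r')=\eta_0/2$; it exists since $\liminf_{s\to0}S=0$. The limit at scale $r'$ is a bubble by the previous case. But its function $S_\infty$ is at least $\eta_0/2$ on $[1,\infty)$, which is impossible for a bubble. ∎

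A *bubble of $u$* is a sequence $\mu\to0$ with $\mu^au(\mu\,\cdot)\to U(\cdot-\xi)$ for some $\xi$. For large fixed $R$ we have $S_->S_+$ at $R\mu$. The *neck* of the bubble is the first $r>R\mu$ with $S_-(r)=S_+(r)$, or $r=\rho$ if there is no such radius below $\rho$. The bubble is *balanced* if $S_+(r)\ge cS_-(r)$ for some fixed $c>0$. This is automatic if $r<\rho$.

**Lemma 2.4.** *A bubble of $u$ with neck $r$ satisfies $r/\mu\to\infty$, $M(r)=(1+o(1))(2\mu)^a$, and*
$$\begin{aligned}\int\chi_ru^{p+1}x\cdot\nabla K&=\varepsilon\mu^2\omega\Big(\langle H\xi,\xi\rangle+\frac{\operatorname{tr}H}{n-2}+o(1)\Big),\\ \int\chi_ru^{p+1}\nabla K&=\varepsilon\mu\,\omega\,(H\xi+o(1)).\end{aligned} \tag{2.7}$$
*If it is balanced, then $\xi=0$, $q\in\mathscr K^-$, $S(r)^2\asymp\varepsilon\mu^2$, and*
$$b(r)=(1+o(1))\,2^a\Lambda_q\mu^{2-a}. \tag{2.8}$$
*If $\varepsilon=1$, then $r<\rho$.*

*Proof.* For the limit bubble, $S_->S_+$ at all large radii, so $r/\mu\to\infty$. On $[R\mu,r]$ the function $S$ decreases and $S\le2S_-$. By (2.4), $M=(1+O(R^{-2\sigma}))M(R\mu)$ there. This gives the value of $M(r)$, and $u\le CU_\mu$ for $\mu\le|x|\le4r$. Now (2.7) follows by dominated convergence, using Lemma 2.1 for $|x|\le\mu$.

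If the bubble is balanced, the first formulas of (2.5) and (2.7) give $S(r)^2\le C\varepsilon\mu^2$. The second formulas then give $H\xi=O(\mu/r)+o(1)$, so $\xi=0$. Returning to the first formulas and using (2.1), we get $\operatorname{tr}H<0$, $S(r)^2\asymp\varepsilon\mu^2$ and (2.8).

If $\varepsilon=1$ and $r=\rho$, then $S(r)^2\le C\mu^{2a}=o(\mu^2)$. The same formulas give $\xi=0$ and $\operatorname{tr}H=0$, a contradiction. ∎

A *scale* of $v$ at $q$ is a local maximum point of $S$ in $(0,\rho)$. At a scale, $S>\eta_0$. Suppose that all bubbles at $q$ are balanced. The function $S$ of $U$ has exactly one critical point, a non-degenerate maximum at $1$ (Appendix B). Therefore the sequences of scales tending to $0$ are exactly the bubbles of $u$, up to factors $1+o(1)$. The ratio of two different such scales tends to $0$ or $\infty$.

**Proposition 2.1.** *Suppose that all bubbles at $q$ are balanced, as is the case when $\varepsilon=1$. Let $\mu_1\to0$ be a scale with neck $r$. Let $\mu_1>\mu_2>\cdots$ be all the scales not exceeding $\mu_1$, finite or infinite in number. Then:*

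*(i) $\mu_{j+1}^{a-2}=(1+o(1))\Lambda_q\mu_j^a$, uniformly in $j$.*

*(ii) $u(x)=(1+o(1))\big(b(r)+\sum_jU_{\mu_j}(x)\big)$ whenever $x\to0$ and $0<|x|\le6r$.*

*(iii) If $\varepsilon=1$, there is a next larger scale, and it tends to $0$.*

*Proof.* Let $\mu<\nu$ be consecutive scales tending to $0$. On $[R\mu,\nu/R]$ the maximum of $S$ is attained at an endpoint, so it is $O(R^{-a})$. Apply (2.4) and then let $R\to\infty$. This gives
$$S(s)=(1+o(1))\big((2\mu/s)^a+(2s/\nu)^a\big)\qquad\text{for }\mu\ll s\ll\nu,$$
and $b=(1+o(1))(2/\nu)^a$ at the neck of $\mu$. Together with (2.8), this proves (i).

With Lemma 2.2(i), the same formula proves (ii) between consecutive scales. The same argument applies for $\mu_1\ll|x|\le6r$, and below a last scale, where we take $r_1=0$ in (2.4). For $|x|\asymp\mu_j$, (ii) is the convergence to $U$.

If (iii) fails, then by Lemma 2.3 there is a fixed $\rho'$ with $S\le\eta_0$ on $[r,\rho']$. Then $b(r)\le2b(\rho')\le C$ by (2.4). This contradicts (2.8), since $a>2$. ∎

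### 2.2. Proof of Theorem 1.1

By Lemma 2.1, a subsequence converges in $L^p$, and locally uniformly off $\mathscr K$, to a solution $v\ge0$ of (1.2). Put $\theta=a/(a-2)$. At each $q\in\mathscr K$ we may assume that one of two cases holds.

*Case 1: the scales at $q$ stay away from $0$.* By Lemma 2.3, $S\le\eta_0$ on a fixed interval $(0,\rho']$. So $v_i$ is uniformly bounded near $q$.

*Case 2: some scale tends to $0$.* Then $q\in\mathscr K^-$. By Proposition 2.1 there is a fixed $\rho'$ such that, for large $i$, every scale $\mu<\rho'$ is preceded by a scale comparable to $\mu^{1/\theta}$. So for each small fixed $s$ and all large $i$, there is a scale in $[s^{2\theta},s]$. We have $S>\eta_0$ at the scales, and $S(r)\le Cr$ at their necks by (2.6). In the limit, $v$ is unbounded near $q$ and satisfies the condition of Definition 1.1.

If $v\equiv0$, only Case 1 occurs, so $v_i\to0$ uniformly. This contradicts $\max v_i\le\max K_i\,(\max v_i)^p$. Part 1 is proved. Part 2 is Proposition 2.1 for the constant sequence $v$.

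For part 3, let $k\to\infty$ be the number of scales of $v_i$ below $\rho'$. Apply Proposition 2.1(ii), with $\mu_1\to0$ so slowly that the number of larger scales and the volume in $B\setminus B_r$ are both $o(k)$. We get
$$\int_Bv_i^{p+1}=(\omega_q+o(1))\,k. \tag{2.9}$$
Since $\log\mu_{j+1}=\theta\log\mu_j+O(1)$, we also have $\log\log\max_Bv_i=k\log\theta+O(1)$. ∎

### 2.3. On the case of curvatures close to a constant

**Proposition 2.2.** *Let $\varepsilon\to0$ and $v\in\mathscr M_K$. Along a subsequence, (1.6) and (1.7) hold for a fixed core and some $k=k(i)\in\mathbb N^T$.*

*Proof.* Let $v_\infty$ be the limit of $v$, and suppose first that $v_\infty\ne0$. At each $q$, Lemma 2.3 and a diagonal argument give $\liminf_{r\to0}S_\infty=0$. By (2.6), $S_\infty$ has no critical point in $\{S_\infty\le\eta_0\}$. So $v_\infty$ is bounded, and $v_\infty=V_z$ for some $z$ by (A1).

Whether or not $v_\infty=0$, we may decrease $\rho$ so that $S_\infty<\eta_0/2$ on $(0,\rho]$. Then all scales tend to $0$. Let $T$ be the set of critical points at which there are scales. At the other critical points, $S\le S(\rho)<\eta_0$ and $v$ is bounded.

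For $q\in T$, let $\mu_q$ be the bubble given by the supremum of the scales, and let $r_q$ be its neck. On $[R\mu_q,\rho]$, $S$ has no local maximum, so (2.4) applies. All smaller bubbles have necks below $\rho$ and are balanced.

*Case $v_\infty=V_z$.* Since $S(r_q)\to0$, we have $r_q\to0$, so $\mu_q$ is balanced. By (2.4), $b(r_q)\to2^aV_z(q)$. Thus (2.8) and Proposition 2.1 give (1.7). Proposition 2.1(ii), together with Lemma 2.2(i),(ii) outside the necks, gives (1.6). The integrand of the Kazdan–Warner identity (A3), divided by $\varepsilon$, is dominated by $C\operatorname{dist}(\cdot,\mathscr K)^{1-n}$. In the limit we get $\nabla\Gamma_f(z)=0$.

*Case $v_\infty=0$.* Then $T\ne\emptyset$. Let $\mu_*=\mu_{q_*}$ be the largest of the $\mu_q$, and let $\mathfrak m=\int Kv^p\to0$. Outside the balls $B_\rho$ we have $v\le C\mathfrak m$, as in Lemma 2.2(i).

By (2.4), the mass of $Kv^p$ outside the balls $B_{R\mu_q}$, $q\in T$, is at most $(CR^{-2\sigma}+o(1))\mathfrak m$. Hence $\mathfrak m\asymp\mu_*^a$, and $v\le C\mu_*^a$ outside the balls $B_{r_q}$. Moreover, at each $q\in T$,
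$$b(r_q)=2^a\sum_{q'\in T\setminus\{q\}}g_{qq'}\mu_{q'}^a+o(\mu_*^a). \tag{2.10}$$
For $q\ne q_*$, it follows that $\mu_q$ is balanced and $r_q^2\asymp\mu_q/\mu_*$.

Suppose that $\mu_q=o(\mu_*)$ for all $q\in T\setminus\{q_*\}$. Apply (A3) to the dilation and the translations of the chart at $q_*$.

- By (2.5), the part cut off by $\chi_{r_q}$ at $q\ne q_*$ is $O(\varepsilon\mu_q^2/r_q)=o(\varepsilon\mu_*^2)$.
- The part outside all the cutoffs is $O(\varepsilon\mu_*^n)$.

So both integrals in (2.7) at $q_*$ are $o(\varepsilon\mu_*^2)$. This forces $\xi=0$ and $\operatorname{tr}H=0$, a contradiction.

Therefore some other $\mu_q$ is comparable to $\mu_*$, and $\mu_*$ is balanced too. By (2.8) and (2.10), $\varepsilon\mu_q^{2-a}\asymp\mu_*^a$ for all $q\in T$. Hence $\mu_q\asymp\varepsilon^{1/(2a-2)}$, and the limits $t_q$ of $\mu_q\varepsilon^{-1/(2a-2)}$ solve (1.5). Proposition 2.1 gives (1.7), and (1.6) near $T$. Away from $T$, (1.6) follows from the concentration of the mass of $Kv^p$. ∎

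## 3. The counting formulas and existence results

### 3.1. Existence and uniqueness of towers

For $q\in\mathscr K^-$ put
$$r_q(\mu)=\big(\mu^{2a-2}/\Lambda_q\big)^{1/2a}.$$
By Lemma 2.4, a neck below $\rho$ equals $(1+o(1))r_q(\mu)$. We study the equation
$$v=G(F_0+1_DKv^p) \tag{3.1}$$
along sequences of data $(K,D,F_0,v_0,\bar\mu_q)$, with $T\subset\mathscr K^-$ fixed. There are three settings.

- **(I)** $\varepsilon=1$, $T\ne\emptyset$ and $\bar\mu_q\to0$. The set $D$ is a union of open balls $D_q$, $q\in T$, with $B_{4r_q(\bar\mu_q)}\subset D_q\subset B_{6r_q(\bar\mu_q)}$. The function $F_0$ is positive and continuous on $E=\mathbb S^n\setminus D$ and vanishes on $D$. Finally, $v_0=GF_0$ satisfies $K(q)^{1/(p-1)}v_0=(1+o(1))\Lambda_q\bar\mu_q^{2-a}$ on $D_q$.
- **(II)** $\varepsilon\to0$, $f\in\mathscr N^*$, $D=\mathbb S^n$ and $F_0=0$. The data $T,v_0,\bar\mu_q$ come from a core of type (a).
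- **(III)** The same, with a core of type (b).

**Definition 3.1.** An *$\eta$-tower of height $k\in\overline{\mathbb N}^{\,T}$* is a solution of (3.1), continuous off $T$, for which (1.7) holds and (1.6) holds on $D$, with each $o(1)$ bounded in absolute value by $\eta$. In settings (II) and (III) we consider only finite heights.

For small $\eta$ and large $i$, a tower determines its height, because its scales are widely separated.

**Proposition 3.1.** *There is a sequence $\eta\to0$ such that, for large $i$, an $\eta$-tower of every height exists.*

*Proof.* For fixed $i$, towers of infinite height arise as limits of finite ones. So let $k$ be finite; all estimates will be uniform in $k$. It suffices to construct a $C\eta$-tower for each small fixed $\eta$ and all large $i$.

*Step 1: the bubbles.* For $\alpha=(q,j)$ with $j\le k_q$, take parameters $|\xi_\alpha|\le\eta$ and $|\lambda_\alpha-1|\le\eta$. Put
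$$\mu_{q,1}=\lambda_{q,1}\bar\mu_q,\qquad\mu_{q,j}^{a-2}=\lambda_{q,j}\Lambda_q\mu_{q,j-1}^a\quad(j\ge2),\qquad e_\alpha=\varepsilon\mu_\alpha^2 .$$
Let $V_\alpha$ be the function on the sphere that corresponds to $U_{\mu_\alpha}(\cdot-\mu_\alpha\xi_\alpha)$ in the chart at $q$, and let $K_\alpha=K/K(q)$. In setting (II) we add an index $\alpha=0$, with $V_0=V_{z'}$, $|z'-z|\le\eta$, $K_0=K$ and $e_0=\varepsilon$.

Let $\Omega_\alpha$ be the part of $D$ where $V_\alpha$ is the largest bubble, and put
$$W_\alpha=\Big(GF_0+\sum_{\beta\ne\alpha}V_\beta\Big)\Big/V_\alpha .$$
Since the scales are widely separated, $W_\alpha\le C$ on $\Omega_\alpha$.

For $\alpha=(q,j)$, let $h_\alpha$ be $K(q)^{1/(p-1)}$ times the value at $q$ of $GF_0$ plus all bubbles other than $V_{q,l}$, $l\ge j$. By the choice of the scales, $h_\alpha\mu_\alpha^a\asymp e_\alpha$. We claim that, in the frame of $V_\alpha$,
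$$\int|K_\alpha-1|+\int_{\Omega_\alpha}W_\alpha\le Ce_\alpha,\qquad|\mathbb S^n\setminus\Omega_\alpha|+\int_{\Omega_\alpha}(W_\alpha+|K_\alpha-1|)W_\alpha=o(e_\alpha), \tag{3.2}$$
$$\int Y\big(K_\alpha-1+p1_{\Omega_\alpha}W_\alpha\big)=\Big(\frac\omega ne_\alpha H\xi_\alpha,\ \frac{4^a}{c_0}\big(h_\alpha\mu_\alpha^a-\Lambda_q\mu_\alpha^2\big)\Big)+o(e_\alpha). \tag{3.3}$$

Indeed, $(\mu_{q,j+1}/\mu_{q,j})^a\asymp e_{q,j+1}=o(e_\alpha)$. So the bubbles $V_{q,l}$ with $l>j$ contribute $o(e_\alpha)(1+|y+\xi_\alpha|^{-2a})$ to $W_\alpha$. The remaining part of $W_\alpha$ is at most $Ce_\alpha(1+|y|)^{2a}$ on $\Omega_\alpha\cup(D\cap B_\rho)$. For bounded $y$ it equals $(1+o(1))h_\alpha\mu_\alpha^a(1+|y|^2)^a$. Hence $\Omega_\alpha$ contains
$$\{|y|\le ce_\alpha^{-1/2a},\ |y+\xi_\alpha|\ge e_\alpha^{1/2a}\},$$
whose complement has measure $O(e_\alpha^{n/2a})=o(e_\alpha)$. Also $|K_\alpha-1|\le Ce_\alpha(1+|y|^2)$, and for bounded $y$,
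$$K_\alpha-1=\tfrac12e_\alpha\langle H(y+\xi_\alpha),y+\xi_\alpha\rangle+o(e_\alpha).$$
All these majorants are integrable, since $2a<n$. Dominated convergence, (B.1) and (2.1) give the claim.

For $\alpha=0$ we have $W_0=o(\varepsilon)\operatorname{dist}(\cdot,T)^{-2a}$. So (3.2) holds, and the left side of (3.3) is $\varepsilon$ times an invertible linear image of $\nabla\Gamma_f(z')$, up to $o(\varepsilon)$.

*Step 2: one equation for each bubble.* We seek
$$v=GF_0+\sum_\alpha V_\alpha(1+w_\alpha),$$
where $w_\alpha$ is continuous and orthogonal to $Y$ in the frame of $V_\alpha$. In that frame put
$$Z_\alpha=1_{\Omega_\alpha}K_\alpha(v/V_\alpha)^p-1-pw_\alpha .$$
If $(1-pG)w_\alpha=GZ_\alpha$ for all $\alpha$, then $V_\alpha(1+w_\alpha)=G(1_{\Omega_\alpha}Kv^p)$ on the original sphere, and summation gives (3.1). We first solve
$$(1-pG)w_\alpha=\Pi GZ_\alpha, \tag{3.4}$$
where $\Pi$ removes the component along $Y$.

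Let $\|w\|=\max_\alpha\|w_\alpha\|_\infty$ be small. A change $\dot w$ of $w$ changes $Z_\alpha$ pointwise by at most
$$C\big(1_{\mathbb S^n\setminus\Omega_\alpha}+1_{\Omega_\alpha}(|K_\alpha-1|+W_\alpha+\|w\|)\big)\|\dot w\| .$$
By (3.2) and (A2), system (3.4) is a contraction on a small fixed ball. Its solution satisfies $\|w\|=o(1)$ and depends continuously on the parameters.

Taylor expansion and (3.2) give
$$\big\|Z_\alpha-(K_\alpha-1+p1_{\Omega_\alpha}W_\alpha)\big\|_1\le o(e_\alpha)+o(1)\|w_\alpha\|_1 .$$
Since $\|w_\alpha\|_1\le C\|Z_\alpha\|_1$, we get $\|w_\alpha\|_1\le Ce_\alpha$. So $\int YZ_\alpha$ equals the left side of (3.3) up to $o(e_\alpha)$.

*Step 3: the parameters.* It remains to solve $\int YZ_\alpha=0$ for all $\alpha$. Up to continuous errors $o(1)$, these equations are $H\xi_\alpha=0$ and $h_\alpha\mu_\alpha^{a-2}/\Lambda_q=1$, together with $\nabla\Gamma_f(z')=0$ in setting (II).

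For $j\ge2$ the scalar equation reads $\lambda_{q,j}(1+|\xi_{q,j-1}|^2)^{-a}=1$. For $j=1$ it reads:

- $\lambda_{q,1}^{a-2}=1$ in setting (I);
- $\lambda_{q,1}^{a-2}V_{z'}(q)=V_z(q)$ in setting (II);
- system (1.5) for $(\lambda_{q,1}t_q)_q$ in setting (III).

In the variable $X=(\xi_\alpha,\lambda_\alpha-1,z'-z)$, the whole system has the form $LX+O(|X|_\infty^2)+o(1)=0$. The matrix $L$ is block diagonal, with blocks from a fixed finite list. They are invertible by non-degeneracy. Brouwer's theorem gives a solution with $|X|_\infty\le\eta$, and $v$ is then a $C\eta$-tower. ∎

Put $\delta=1/a$ and $\mathsf d=\operatorname{dist}(\cdot,T)$, with $\mathsf d=1$ if $T=\emptyset$.

**Proposition 3.2.** *Let $\eta\to0$. Let $v,v'$ be $\eta$-towers of the same height, for data that agree except that $F_0$ may be replaced by $F_0'$. Let $(\varphi,F_1)$ be one of the following.*

- *$\varphi=v-v'$ and $F_1=F_0-F_0'$.*
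- *In setting (I) with $v=v'$: any $F_1\in L^\infty(E)$ and any solution $\varphi=O(\mathsf d^{-a-\delta})$ of*
$$\varphi=G(F_1+p1_DKv^{p-1}\varphi). \tag{3.5}$$

*Then for large $i$,*
$$\tau:=\sup_D\mathsf d^{a+\delta}|\varphi|\ \le\ \vartheta:=\sup_E|F_1|/F_0,$$
*where $\vartheta=0$ in settings (II) and (III). In particular, the $\eta$-tower of a given height is unique.*

*Proof.* Suppose that $\tau>\vartheta$ along a sequence. Write $\varphi=G\Psi$ with
$$\Psi=F_1+1_D\mathcal V\varphi,\qquad\mathcal V=K\frac{v^p-v'^p}{v-v'}\asymp(v+v')^{p-1},$$
where quotients mean derivatives at points with $v=v'$. On $D$ we have $\mathcal V\le C\mathsf d^{-2\sigma}$.

*Step 1: where $\tau$ is attained.* We have $G(\mathsf d^{-2\sigma-a-\delta})\le C\mathsf d^{-a-\delta}$. In setting (I), also $|GF_1|\le\tau v_0=o(\tau)\mathsf d^{-a-\delta}$ on $D$. Hence at some point of $D$, both $\mathsf d^{a+\delta}|\varphi|\ge c\tau$ and $\mathsf d^a(v+v')\ge c$. After exchanging $v$ and $v'$ if necessary, either $\mathsf d\asymp\mu_{q,j}$ at this point, with $q$ the nearest point of $T$, or we are in setting (II) and $\mathsf d\ge c$.

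In the second case, $\varphi/\tau$ converges to a nonzero integrable solution of $\varphi_\infty=pG(V_z^{p-1}\varphi_\infty)$. By (A2), $\varphi_\infty=\dot z\cdot\nabla_zV_z$ with $\dot z\ne0$. Subtract the identities (A3) for $v$ and $v'$, and divide by $\varepsilon\tau$. The integrand is dominated by $C\mathsf d^{1-n-\delta}$. In the limit we get $\nabla^2\Gamma_f(z)\dot z=0$, a contradiction.

So the first case holds. Put $\mu=\mu_{q,j}$ and $\tau'=\tau\mu^{-\delta}$.

*Step 2: the limit at scale $\mu$.* We claim that $\mu'_{q,j}/\mu\to1$. This needs proof only if $v\ne v'$ and $j\ge2$. Then $|\varphi|\le v+v'$ gives $\tau'\le C$, and so $\mathsf d^a|v-v'|\le C(\mu/\mathsf d)^\delta$. This tends to $0$ where $\mathsf d\ge c\mu_{q,j-1}$. So the scales of $v$ and $v'$ in that range match one to one, and $\mu'_{q,j-1}/\mu_{q,j-1}\to1$. As the heights agree, (1.7) proves the claim.

We now work in the chart at $q$, and keep the names $\varphi,\Psi,\mathcal V$ for the transformed functions. The functions $\mu^a\varphi(\mu\,\cdot)/\tau'$ converge locally uniformly off $0$ to a nonzero solution of $\varphi_\infty=pI(U^{p-1}\varphi_\infty)$ with $|\varphi_\infty|\le C|y|^{-a-\delta}$. In the frame of $U$ it is integrable. By (A2),
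$$\varphi_\infty=\gamma\,\partial_\lambda U_\lambda|_{\lambda=1}+\gamma'\cdot\nabla U,\qquad(\gamma,\gamma')\ne0 .$$
We call setting (III) with $j=1$ the *coupled case*. In it we take such limits at all $q'\in T$, with the same $\tau'$, and obtain coefficients $\gamma_{q'}$.

*Step 3: the neck carries little of $\Psi$.* Let $r=r_q(\mu)$, except that $r=\rho$ in the coupled case. Put
$$s=(\mu/r)^a,\qquad b_*=2^a\Lambda_q\mu^{2-a}.$$
Then $s^2\asymp\varepsilon\mu^2$ and $b_*r^a\asymp s$. Define $\mathcal N_R$ as follows.

- If $j\ge2$, let $\mathcal N_R=\{R\mu<|x|<\nu/R\}$ with $\nu=\mu_{q,j-1}$. In setting (II) with $j=1$, use the same set with $\nu=1$. In both cases $r^2\asymp\mu\nu$.
- In setting (I) with $j=1$, let $\mathcal N_R=D_q\setminus B_{R\mu}$.
- In the coupled case, let $\mathcal N_R$ be the complement of the balls $B_{R\mu_{q',1}}$ around the points $q'\in T$.

Each annulus $\{r/R'\le|x|\le4r\}$ with $R'$ fixed lies in $\mathcal N_R$ for large $i$. On $\mathcal N_R$, $v+v'$ is bounded by a multiple of the sum of the bubbles that border $\mathcal N_R$. So Lemma B.1 gives
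$$I(1_{\mathcal N_R}\mathcal VU_r)\le CR^{-2\sigma}U_r .$$
In the coupled case we apply that lemma with $r=1$ in each chart; note that $U_1$ always represents a constant on the sphere.

Write $\|\Psi\|_{(r)}=\int|\Psi|U_r$. Since $|\varphi|\le I|\Psi|$ and $I$ is symmetric,
$$\|1_{\mathcal N_R}\Psi\|_{(r)}\le CR^{-2\sigma}\|\Psi\|_{(r)} .$$
Off $\mathcal N_R$ we use the bounds $|\mathcal V\varphi|\le C\tau\mathsf d^{a-\delta-n}$ on $D$ and $|F_1|\le\tau F_0$.

- The ball $B_{R\mu}$ contributes at most $C_R\tau's$ to $\|\Psi\|_{(r)}$. So do the other balls in the coupled case.
- In the other cases, the rest of $D\setminus\mathcal N_R$ contributes at most $C_R\tau r^a\nu^{-a-\delta}=o(\tau's)$. Here we take $\nu=1$ in setting (I) with $j=1$, where $r^a\le s$.
- $F_1$ contributes at most $C\tau s=o(\tau's)$.

Fixing one large $R$ first, we obtain
$$\|\Psi\|_{(r)}\le C\tau's,\qquad\|1_{\mathcal N_R}\Psi\|_{(r)}\le CR^{-2\sigma}\tau's . \tag{3.6}$$
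Let $M_\Psi,b_\Psi$ be the quantities $M(r),b(r)$ formed with $\Psi$. Letting $R\to\infty$ gives
$$M_\Psi=\tau'(a\gamma+o(1))(2\mu)^a,\qquad b_\Psi=\tau'(\beta+o(1))b_* . \tag{3.7}$$
Here $\beta=0$, except in the coupled case, where
$$\beta=a\sum_{q'\ne q}g_{qq'}t_{q'}^a\gamma_{q'}\Big/\sum_{q'\ne q}g_{qq'}t_{q'}^a .$$

Write $u=I(F)$ and $u'=I(F')$. Integration of (1.6) gives $M(r)=(1+o(1))(2\mu)^a$ for both. Evaluating $u=I(F)$ at $|x|=r/R$, comparing with (1.6) and (1.7), and letting $R\to\infty$, gives $b(r)=(1+o(1))b_*$ for both.

*Step 4: Pohozaev identities.* Put $\mathcal U=\dfrac{u^{p+1}-u'^{p+1}}{(p+1)(u-u')}$. By (A.1) and (A.2), for $X=x$ or $X$ constant,
$$\int\mathcal U\varphi\,X\cdot\nabla(\chi_rK)=-\mathcal B_X^r(\Psi,F+F'). \tag{3.8}$$
There is no contribution from the origin. For $u$ and $u'$ separately, this follows as in Lemma 2.2(iii). For a solution of (3.5), the terms at an inner radius $r'$ are $O(S(r')r'^{-1-\delta})$ by (A.3). If $k_q$ is finite, then $S(r')=O(r'^a)$. If $k_q=\infty$, take $r'=r_q(\mu_{q,l})$; the terms are then $O(\mu_{q,l}^{1/a^2})$, and we let $l\to\infty$.

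Take $X=x$. On $\mathcal N_R\cap B_{2r}$ we have $|\mathcal U\varphi|\le CU_\mu|\Psi|$. By (3.6), the term containing $\nabla\chi_r$ is $o(\tau's^2)$, and the rest of $\mathcal N_R$ contributes $O(R^{2-2a}\tau's^2)$. On $B_{R\mu}$ we use dominated convergence. By (2.1), the left side of (3.8) is
$$\tau'\varepsilon\mu^2\Big(\int\langle Hy,y\rangle U^p\varphi_\infty+o(1)\Big)=-\frac a{c_0}4^a\Lambda_q\mu^2\tau'\,(2\gamma+o(1)).$$
By (A.4), (3.6) and (3.7), the right side is
$$-\frac a{c_0}4^a\Lambda_q\mu^2\tau'\,(a\gamma+\beta+o(1)).$$
Hence $(2-a)\gamma=\beta$. If $\beta=0$, then $\gamma=0$. In the coupled case this relation holds at every point of $T$, and it says that $(t_q\gamma_q)_q$ lies in the kernel of the linearization of (1.5). So again $\gamma=0$.

Finally, take the constant vector fields. In the same way, the left side of (3.8) is $\tau'\varepsilon\mu\big(-\frac{a\omega}nH\gamma'+o(1)\big)$. By (A.3), the right side is $O(\tau's^2/r)=o(\tau'\varepsilon\mu)$. So $\gamma'=0$, contradicting $(\gamma,\gamma')\neq0$. ∎

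### 3.2. Proof of Theorems 1.2, 1.3 and 1.4

Let $\overline{\mathscr M}=\{(v,K):K\in\mathscr A,\ v\in\overline{\mathscr M}_K\}\subset L^1\times C^2$. By Theorem 1.1, its projection to $\mathscr A$ is proper. We first give it local charts.

**Proposition 3.3.** *Let $(v_*,K_*)\in\overline{\mathscr M}$ and $T=\operatorname{Sing}(v_*)$. There is a union $D$ of small balls around the points of $T$ with the following property. Put $E=\mathbb S^n\setminus D$ and $F_*=K_*v_*^p|_E$. For $k\in\overline{\mathbb N}^{\,T}$ and $(F_0,K)$ in a neighborhood $\mathscr O$ of $(F_*,K_*)$ in $C(E)\times C^2$, there are solutions $\mathbf v(k,F_0,K)$ of (3.1), singular exactly where $k_q=\infty$, such that*
$$\Theta(k,F_0,K)=F_0-K\,\mathbf v(k,F_0,K)^p|_E\in C(E)$$
*satisfies:*

*(i) $\Theta$ and $\partial_{F_0}\Theta$ are continuous in $(k,F_0,K)$, and $\partial_{F_0}\Theta$ is the identity minus a compact operator.*

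*(ii) The map $(k,F_0,K)\mapsto(\mathbf v,K)$ is a homeomorphism from a neighborhood of $(\infty,F_*,K_*)$ in $\Theta^{-1}(0)$ onto a neighborhood of $(v_*,K_*)$ in $\overline{\mathscr M}$.*

*(iii) Let $\mathscr P=\{\psi\in C^2:\psi=0\text{ on }D\}$. The map $(F_0,\psi)\mapsto\Theta(k,F_0,K+\psi)$, $\psi\in\mathscr P$, is $C^1$ with surjective derivative.*

*Proof.* If $T=\emptyset$, take $D=\emptyset$ and $\mathbf v=GF_0$. Let $T\ne\emptyset$.

Let $\bar\mu_q$ run through the scales of $v_*$ at $q$ as $i\to\infty$, and put $D_q=B_{5r_q(\bar\mu_q)}$. By (2.8) and the kernel comparison in the proof of Lemma 2.2(i), the data $(F_*,K_*)$ are in setting (I). Choose neighborhoods $\mathscr O_i$ so small that every sequence of data from $\mathscr O_i$ is in setting (I).

Next choose shrinking neighborhoods $\mathscr U_i$ of $(v_*,K_*)$ in $\overline{\mathscr M}$ such that each $(v,K)\in\mathscr U_i$ has $(Kv^p|_E,K)\in\mathscr O_i$, and has a scale within a factor $1+1/i$ of each $\bar\mu_q$. This is possible by Theorem 1.1, and because $\bar\mu_q$ is a strict local maximum of $S$.

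By Propositions 2.1 and 3.1, there is $\eta_i\to0$ such that all elements of $\mathscr U_i$ are $\eta_i$-towers, and all data in $\mathscr O_i$ admit $\eta_i$-towers of every height. Fix $i$ so large that Proposition 3.2 holds throughout $\mathscr O=\mathscr O_i$. Let $\mathbf v(k,F_0,K)$ be the unique $\eta_i$-tower.

These towers are bounded by $C\mathsf d^{-a}$, and the conditions defining them pass to limits in $(k,F_0,K)$. By uniqueness, $\mathbf v$ is continuous with values in $L^1$ and in $C(E)$. It is injective in $k$, and $\overline{\mathbb N}^{\,T}$ is compact. This proves (ii).

By Proposition 3.2, the difference quotients of $\mathbf v$ in a direction $F_1$ are bounded by $C\|F_1\|_\infty\mathsf d^{-a-\delta}$. Their limits solve (3.5), whose solution is unique by the same proposition. So the directional derivative $\varphi$ exists. The map $F_1\mapsto\varphi|_E$ is compact, by the local smoothing of $G$.

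Now let the data $(k,F_0,K)$ converge, and let $F_1$ converge weakly-$*$ in $L^\infty(E)$. The same bound and uniqueness show that $\varphi|_E$ converges uniformly to the solution for the limit data and the limit source. Hence the derivative is continuous in operator norm. This proves (i).

Replacing $K$ by $K+\psi$ does not change $\mathbf v$. So the derivative in (iii) is
$$(F_1,\psi)\mapsto F_1-pK\mathbf v^{p-1}\varphi-\psi\mathbf v^p .$$
Its range has finite codimension and is closed. It therefore contains all functions vanishing on $\partial D$. Given $h\in C(E)$, choose $F_1$ equal to $h$ on $\partial D$, bounded by $\|h\|_\infty$, and supported in a thin collar. Then $h-F_1$ vanishes on $\partial D$, and $\varphi|_E$ is uniformly small by the weak-$*$ continuity just proved. So the range is dense, and (iii) follows. ∎

*Proof of Theorem 1.2.* Call $v\in\overline{\mathscr M}_K$ *non-degenerate* if
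$$\varphi=pG(Kv^{p-1}\varphi),\qquad\varphi=O(\operatorname{dist}(\cdot,\mathscr K)^{-a-\delta})$$
implies $\varphi=0$. Such a $\varphi$ is locally bounded wherever $v$ is. In a chart, the map $\varphi\mapsto pKv^{p-1}\varphi|_E$ identifies these solutions with $\ker\partial_{F_0}\Theta$; it is injective by Proposition 3.2. Let $\mathscr G$ be the set of $K\in\mathscr A$ for which all elements of $\overline{\mathscr M}_K$ are non-degenerate.

By Proposition 3.3(i), the degenerate elements form a closed subset of $\overline{\mathscr M}$. Since the projection is proper, $\mathscr G$ is open.

For density, cover $\overline{\mathscr M}$ by countably many closed sets, each contained in a chart. The degenerate part of such a set projects onto a closed subset of $\mathscr A$, and we claim that this subset has empty interior. Fix $K$ and $k$. By Proposition 3.3(iii), the zeros of $(F_0,\psi)\mapsto\Theta(k,F_0,K+\psi)$ form a separable $C^1$ manifold, and its projection to $\mathscr P$ is Fredholm of index $0$. The regular values of such a map are residual [22]. There are only countably many $k$, so there are arbitrarily small $\psi$ for which all zeros in the chart are non-degenerate. This proves the claim, and $\mathscr G$ is dense by Baire's theorem.

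Let $K\in\mathscr G$ and $v_*\in\overline{\mathscr M}_K$. Apply the implicit function theorem with $k$ as a parameter. For some $k_0$, the map $\Theta(k,\cdot,K)$ has exactly one zero near $F_*$ for each $k\in[k_0,\infty]^T$, and this zero depends continuously on $k$. So $v_*$ has a compact open neighborhood homeomorphic to $[k_0,\infty]^T\subset\overline{\mathbb N}^{\,T}$.

Finitely many such neighborhoods cover $\overline{\mathscr M}_K$. Make them disjoint by subtraction. A compact open subset of $\overline{\mathbb N}^{\,T}$ is a finite disjoint union of products whose factors are single integers or intervals $[l,\infty]$. This proves the structure statement.

On a piece $\overline{\mathbb N}^{\,T}$, the index $k_q$ differs from the number of scales counted in (2.9) by a bounded amount. Hence
$$\operatorname{Vol}(v_k)=\sum_{q\in T}\omega_qk_q+o(|k|)\qquad\text{as }|k|\to\infty .$$
So the piece contains $(1+o(1))V^{\#T}\big/\big((\#T)!\prod_{q\in T}\omega_q\big)$ elements of $\mathscr M_K$ with volume at most $V$. The pieces with $\#T=d$ correspond, through their points $(\infty,\dots,\infty)$, to the elements with $d$ singular points. Summation gives (1.4). ∎

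*Proof of Theorem 1.3.* Use the chart at $(v,K)$. By Proposition 3.3(i),(iii), the derivative in $(F_0,\psi)$ at $k=\infty$ restricts to an isomorphism on a closed subspace. The implicit function theorem gives zeros $(k,F_0(k),K+\psi(k))$ of $\Theta$ that tend to $(\infty,F_*,K)$ as all $k_q\to\infty$. For finite $k$, the corresponding solutions lie in $\mathscr M_{K+\psi(k)}$, and they converge to $v$. The statement on blow up sets now follows from Theorem 1.1. ∎

*Proof of Theorem 1.4 and Corollary 1.1.* It suffices to argue along an arbitrary sequence $\varepsilon\to0$, $\tilde f\to f$. There are finitely many cores. By Propositions 2.2 and 3.1, there is $\eta\to0$ such that every element of $\mathscr M_K$ is an $\eta$-tower over some core, and every core carries $\eta$-towers of all finite heights. They are unique by Proposition 3.2. By (1.6), different cores or heights give different functions.

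A critical point of $\Gamma_f$ yields one solution with $l$ bubbles for each way of writing $l-1$ as an ordered sum of $m$ nonnegative integers. A solution of (1.5) yields one for each way of writing $l$ as an ordered sum of $\#T$ positive integers. This gives the formula.

Such a solution has volume $(1+o(1))l\omega$, and $N_{\mathscr K^-}\ge1$ if $m\ge2$. The corollary follows. ∎

## Appendix A

We use the standard local Hölder and Schauder estimates for Riesz potentials (see [12, Section 2]) and the following known facts.

**(A1)** Every positive locally bounded solution of $u=I(u^p)$ on $\mathbb R^n$ is some $U_\mu(\cdot-\xi)$ [10, 14]. On the sphere, these are the functions $V_z$.

**(A2)** The eigenvalues of $G$ on spherical harmonics decrease strictly with the degree, and $GY=Y/p$. The operator $G$ is compact on $L^s$ and on $C(\mathbb S^n)$, and it maps $L^1$ to $L^s$ for $s<n/2a$. Hence the kernel of $1-pG$ in $L^1$ is spanned by the components of $Y$. In each of these spaces, $1-pG$ is invertible on the functions orthogonal to $Y$. Also, $\|Gh\|_\infty\to0$ if $h$ stays bounded and $\|h\|_1\to0$.

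**(A3)** Every $v\in\mathscr M_K$ satisfies the Kazdan–Warner identity $\int(X\cdot\nabla K)v^{p+1}=0$ for all conformal vector fields $X$; see [12, 17]. By conformal invariance, $\int(X\cdot\nabla f)V_z^{p+1}$ is the derivative of $\Gamma_f$ at $z$ along the Möbius extension of $X$ to the ball. These extensions span $\mathbb R^{n+1}$ at every $z$.

We also need the Pohozaev identity of [12] in a bilinear form. Let $X=x$ or let $X$ be a constant unit vector. Put
$$D_X=X\cdot\nabla+\tfrac an\operatorname{div}X,\qquad k_X(x,y)=D_X|x-y|^{-2a},$$
with $D_X$ acting in $x$. The kernel $k_X$ is antisymmetric. For $X=x$ it equals $a(|y|^2-|x|^2)|x-y|^{-2a-2}$. For $\chi\in C_c^\infty$, define the symmetric form
$$\mathcal B_X(F_1,F_2)=\frac{c_0}2\iint(\chi(x)-\chi(y))\,k_X(x,y)F_1(x)F_2(y)\,dx\,dy .$$
If $F_1,F_2$ are $C^1$ near $\operatorname{supp}\chi$, symmetrizing the principal value integrals gives
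$$\int\chi\,\big(F_1D_XI(F_2)+F_2D_XI(F_1)\big)=2\mathcal B_X(F_1,F_2).$$
Let $u=I(F)$ and $\varphi=I(\Psi)$, with $F=Ku^p$ and $\Psi=pKu^{p-1}\varphi$ near $\operatorname{supp}\chi$. Integration by parts gives
$$\frac an\int u^{p+1}X\cdot\nabla(\chi K)=-\mathcal B_X(F,F), \tag{A.1}$$
$$\int u^p\varphi\,X\cdot\nabla(\chi K)=-2\mathcal B_X(\Psi,F). \tag{A.2}$$

Fix a smooth radial function $0\le\chi_1\le1$, equal to $1$ on $B_1$ and supported in $B_2$. Let $\chi_r=\chi_1(\cdot/r)$, and let $\mathcal B^r_X$ be the corresponding form. Put
$$\|F\|_{(r)}=\int|F|U_r,\qquad[F]_r=\|F\|_{(r)}+r^{n-a}\sup_{r/2\le|x|\le4r}|F| .$$
For $F\ge0$ we have $\|F\|_{(r)}\asymp S(r)$.

Consider the kernel of $\mathcal B_x^r$, or $r$ times the kernel of $\mathcal B^r_e$ for a unit vector $e$. It is at most $C|x-y|^{-2a}$ if both points lie in $B_{4r}\setminus B_{r/2}$, and at most $CU_r(x)U_r(y)$ otherwise. Hence
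$$|\mathcal B_x^r(F_1,F_2)|+r|\mathcal B_e^r(F_1,F_2)|\le C\|F_1\|_{(r)}[F_2]_r . \tag{A.3}$$
For $|x|<r/R$ and $|y|>4r$ we have $k_x=a|y|^{-2a}(1+O(1/R))$. Let $A=B_{4r}\setminus B_{r/R}$ with $R\ge2$, and let $M_l,b_l$ be $M(r),b(r)$ formed with $F_l$. Then
$$\begin{aligned}\Big|\mathcal B_x^r(F_1,F_2)-\frac a{2c_0}(M_1b_2+M_2b_1)\Big|\le{}&\frac CR\|F_1\|_{(r)}\|F_2\|_{(r)}+C\|1_AF_1\|_{(r)}[F_2]_r\\&+C\|F_1\|_{(r)}\|1_AF_2\|_{(r)} .\end{aligned} \tag{A.4}$$

## Appendix B

Direct computation gives
$$\int U^{p+1}=\omega,\qquad\int|y|^2U^{p+1}=\frac{n\omega}{n-2},\qquad c_0\int U_\mu^p=(2\mu)^a,\qquad\partial_\lambda U_\lambda|_{\lambda=1}=aY_{n+1}U .$$
Consequently, with respect to $U^{p+1}dy$,
$$\int Y\langle e,y\rangle=\Big(\frac{\omega e}n,0\Big),\qquad\frac12\int Y\langle Hy,y\rangle=\Big(0,\frac{\omega\operatorname{tr}H}{n(n-2)}\Big),\qquad p\int Y(1+|y|^2)^a=\Big(0,\frac{4^a}{c_0}\Big). \tag{B.1}$$
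For $u=U$ we have $\Phi=c(\cosh t)^{-ap}$ and $S=e^{-a|\cdot|}*\Phi$. Since $\Phi$ is even and strictly decreasing in $|t|$, we get $tS'(t)<0$ for $t\ne0$, and $S''(0)=a^2S(0)-2a\Phi(0)<0$.

**Lemma B.1.** *For all $\mu,r>0$ and $R\ge1$,*
$$I\big(1_{\{|y|\notin[\mu/R,R\mu]\}}U_\mu^{p-1}U_r\big)\le CR^{-2\sigma}U_r .$$

*Proof.* Write $\ell(s,s')=\min(s/s',s'/s)$. The dyadic annulus $|y|\asymp s$ contributes at $x$ at most
$$C\,\ell(s,\mu)^{2\sigma}\,\ell(s,|x|)^a\,s^aU_r(s)\,|x|^{-a}.$$
We have $\ell(s,|x|)^as^aU_r(s)\le|x|^aU_r(x)$. Sum over the annuli. ∎

**Lemma B.2.** *$\mathscr N^*$ is open and dense in $C^2(\mathbb S^n)$. For $f\in\mathscr N^*$ we have $N_0<\infty$ and $1\le N_T<\infty$.*

*Proof.* Consider a bubble of scale $\mu\to0$ centered at the origin of a chart. In its frame, (B.1) gives
$$\int Yf=\Big(\frac{\omega\mu}n\nabla f(0),\ \frac{\omega\mu^2\Delta f(0)}{n(n-2)}\Big)+o(\mu^2).$$
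This is nonzero for $f\in\mathscr N$. So the critical points of $\Gamma_f$ stay in a compact subset of the ball, locally uniformly in $f$.

For a solution of (1.5), let $t_*$ be a largest component. The equations for the other components give $t_q\asymp t_*^{-a/(a-2)}$. The equation for $t_*$ then gives $t_*^{a-2}\asymp t_*^{a^2/(a-2)}$. So all $t_q\asymp1$. Finiteness and openness follow.

Density follows from Sard's theorem and parametric transversality. Indeed, $f\mapsto\nabla\Gamma_f(z)$ is surjective for each $z$, and the right sides of (1.5) can be varied freely without moving the critical points.

For existence, put $\ell_q=-\kappa\Delta_{g_0}f(q)$ and consider
$$J(s)=\sum_{q\ne q'}g_{qq'}\Big(\frac{s_qs_{q'}}{\ell_q\ell_{q'}}\Big)^{a/2}$$
on the simplex $\{s_q\ge0,\ \sum_{q\in T}s_q=1\}$. The function $J$ is $C^1$, and its zeros are the vertices. The mountain pass theorem on this compact convex set gives a point $s$ with $J(s)>0$ and $\langle\nabla J(s),s'-s\rangle\ge0$ for all $s'$ in the simplex.

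If $s_q=0$, then $\partial_qJ(s)=0$ because $a>2$. Taking for $s'$ the $q$-th vertex gives $-aJ(s)\ge0$, which is false. So $s$ is interior, and $\partial_qJ(s)$ is independent of $q$. A suitable multiple of $(\sqrt{s_q/\ell_q})_q$ then solves (1.5). ∎
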